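\documentclass[12pt,twoside]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\bB}{{\mathbf B}}
\newcommand{\bK}{{\mathbf K}}
\newcommand{\bM}{{\mathbf M}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Nef}{\operatorname{Nef}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Proj}{\operatorname{Proj}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{CC}{Cone Conjecture}

\begin{document}

\title{Bases of Calabi--Yau fibrations}
\author{Claude}
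\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the converse of the canonical bundle formula for
fibrations whose canonical bundle is the pullback of a line
bundle. We determine the bases of fibrations of irreducible
Calabi--Yau varieties, and we reduce the Cone Conjecture for nef
cones of Calabi--Yau pairs to the case without boundary.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

Let $X$ be a complex projective variety with canonical
singularities, and let $f\colon X\to Y$ be a contraction with
$K_X\sim f^*D$, where $D$ is a Cartier divisor. Every contraction
of a Calabi--Yau variety is of this kind. The {\em canonical
bundle formula} (Kawamata~\cite{Ka98}, Fujino, Mori~\cite{FM},
Ambro~\cite{Am04}) is a decomposition of b-divisors of $Y$
$$
\overline{D}\sim_\Q \bK+\bB+\bM .
$$
The discriminant $\bB$ records the singular fibers, and the
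moduli part $\bM$ records the variation of the general fiber.

Three restrictions on this decomposition are known. The trace of
$\bB$ on $Y$ is effective, the multiplicities of $\bB$ are less
than one, and $\bM$ is b-semi-ample. The last one was conjectured
by Prokhorov and Shokurov, and proved by Bakker, Filipazzi, Mauri
and Tsimerman~\cite{BFMT}. We consider the inverse problem of
deciding which decompositions come from a fibration. The answer
is that no other restriction exists:

\begin{thm}\label{main}
Let $D$ be a Cartier divisor on a normal projective variety $Y$,
and let $\bB,\bM$ be $\Q$-b-divisors of $Y$ with
$\overline{D}\sim_\Q\bK+\bB+\bM$. The following are equivalent:
\begin{itemize}
\item[(i)] There exists a contraction $f\colon X\to Y$, with $X$
projective and terminal, such that $K_X\sim f^*D$, the
discriminant of $f$ is $\bB$, and the moduli part of $f$ is
$\Q$-linearly equivalent to $\bM$.
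\item[(ii)] $\bB_Y$ is effective, all multiplicities of $\bB$ are
less than one, and $\bM$ is b-semi-ample.
\end{itemize}
\end{thm}

The new implication is (ii)$\Rightarrow$(i), and its content is
that $X$ carries no boundary. For instance, let $(Y,\Delta)$ be a
{\em Calabi--Yau pair}, that is a projective klt pair with
$K_Y+\Delta\sim_\Q 0$. Then $Y$ is the base of a fibration with
$K_X\sim 0$ and discriminant $\Delta$. This is the converse of
Ambro's theorem~\cite{Am05} that such a base always underlies a
Calabi--Yau pair. The closest earlier constructions that we know
are those of Borcea~\cite{Bo} and Voisin~\cite{Vo}, which realize
quotients of $K3$ surfaces by non-symplectic involutions, and the
twist map of Hunt and Schimmrigk~\cite{HS} for weighted
hypersurfaces.

More is required of $Y$ if $X$ is an irreducible Calabi--Yau
variety (Definition~\ref{icy}). Koll\'ar and Larsen~\cite{KL}
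proved, for $X$ smooth, that $Y$ is rationally connected. The
exact condition is the following.

\begin{thm}\label{irr}
For a normal projective variety $Y$, the following are
equivalent:
\begin{itemize}
\item[(i)] There exists a contraction $X\to Y$, where $X$ is an
irreducible Calabi--Yau variety and $\dim X>\dim Y$.
\item[(ii)] There exist a Calabi--Yau pair $(Y',\Delta')$ and a
birational contraction $Y'\to Y$, such that all quasi-\'etale
covers of $Y'$ are rationally connected.
\end{itemize}
In this case $X$ can be chosen terminal. The two conditions hold
for every variety of Fano type.
\end{thm}

Since we recover the boundary $\Delta$ itself, and not just its
class, the automorphisms of $X$ which descend to $Y$ preserve
$\Delta$. We apply this to the following conjecture, due to
Morrison~\cite{Mo} and Kawamata~\cite{Ka97} for $\Delta=0$, and
to Totaro~\cite{To} for pairs.

\begin{CC}
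Let $(Y,\Delta)$ be a $\Q$-factorial Calabi--Yau pair. The action
of $\Aut(Y,\Delta)$ on the cone $\Nef^e(Y)$ of nef effective
classes has a rational polyhedral fundamental domain.
\end{CC}

\begin{thm}\label{cone}
If the Cone Conjecture holds for all $\Q$-factorial terminal
projective varieties with $K\sim 0$, then it holds for all
$\Q$-factorial Calabi--Yau pairs.
\end{thm}

These results have some limits. Our total spaces are singular in
general, and we do not determine the bases of Calabi--Yau
manifolds. Their dimension grows with the denominators of $\bB$
and $\bM$, so Theorem~\ref{cone} is not a reduction in fixed
dimension. Finally, we do not solve the inverse problem when $D$
is only $\Q$-Cartier (see Remark~\ref{frac}).

The proof of Theorem~\ref{main} has two parts. We first trade the
moduli part for a horizontal boundary on $Y\times\PP^1$. We then
remove the whole boundary by a twisted family of Fermat
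hypersurfaces, which degenerate to cones over its support. The
twist is a relative form of the one in~\cite{HS}. It becomes a
product after a finite base change, so the total space is klt.
Its canonical divisor is Cartier, so it is in fact canonical.

The necessity in Theorem~\ref{irr} follows the argument of
Koll\'ar and Larsen. Theorem~\ref{cone} rests on a criterion of
Looijenga~\cite{Lo}. Descent of polyhedral fundamental domains
along contractions is also used by Gachet, Lin, Stenger and
Wang~\cite{GLSW}.

\section{Preliminary}

We work over $\C$, with the terminology of~\cite{KM}. By a
{\em contraction} we mean a surjective projective morphism of
normal varieties with connected fibers. A {\em quasi-\'etale
cover} is a finite surjective morphism of normal varieties which
is \'etale in codimension one. The identity is allowed.

A {\em sub-pair} $(X,\Delta)$ consists of a normal variety and a
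$\Q$-divisor such that $K_X+\Delta$ is $\Q$-Cartier. It is a
{\em pair} if $\Delta\ge 0$. A projective variety $X$ is of
{\em Fano type} if it underlies a klt pair with $-(K_X+\Delta)$
ample.

A {\em $\Q$-b-divisor} of $Y$, in the sense of Shokurov, assigns
to each birational model $Y'$ a $\Q$-divisor, its {\em trace} on
$Y'$, compatibly with push forward. The divisors of a fixed
rational top form define $\bK$. The pullbacks of a $\Q$-Cartier
divisor $D$ define $\overline{D}$. We call $\bM$
{\em b-semi-ample} if $\bM=\overline{M}$ for a semi-ample
$\Q$-divisor $M$ on some projective model.

A {\em divisorial valuation} of $\C(X)$ has the form $v=c\ord_E$,
where $E$ is a prime divisor over $X$ and $c\in\Q_{>0}$. Its
{\em log discrepancy} $A_{X,\Delta}(v)$ is $c$ times the log
discrepancy of $E$. The sub-pair is {\em klt} if $A_{X,\Delta}>0$.
We use two standard facts:
\begin{itemize}
\item[(V1)] The restriction of a divisorial valuation to a
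subfield containing $\C$ is divisorial or trivial.
\item[(V2)] If $\pi\colon X'\to X$ is proper, surjective and
generically finite, and $K_{X'}+\Delta'=\pi^*(K_X+\Delta)$, then
$A_{X',\Delta'}(v)=A_{X,\Delta}(v|_{\C(X)})$. See the proof
of~\cite[Proposition 5.20]{KM}.
\end{itemize}

\begin{defn}\cite{Ka98,Am04}\label{disc}
Let $(X,\Delta)$ be a projective klt sub-pair, and let
$f\colon X\to Y$ be a contraction with $K_X+\Delta\sim_\Q f^*D$.
For a divisorial valuation $w$ of $\C(Y)$, set
$$
A_f(w)=\min\{A_{X,\Delta}(v);\ v|_{\C(Y)}=w\}.
$$
The {\em discriminant} of $f$ is the b-divisor $\bB$ with
$\mult_P\bB=1-A_f(\ord_P)$ for every prime divisor $P$ over $Y$.
The {\em moduli part} is $\overline{D}-\bK-\bB$. It is defined up
to $\Q$-linear equivalence.
\end{defn}

Thus $A_f(\ord_P)$ is the log canonical threshold of the pullback
of $P$, computed over the generic point of $P$.

\begin{thm}\cite{BFMT}\label{bsa}
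In Definition~\ref{disc}, if $\Delta$ is effective, then the
moduli part is b-semi-ample.
\end{thm}

\section{Fermat twists}

In this section we remove the boundary of a klt pair. For
$m\ge 4$, let
$$
F_m=\{x_0^m=x_1^m+\dots+x_{m-1}^m\}\subset\PP^{m-1}.
$$
This is a simply connected manifold of dimension $m-2$, with
trivial canonical bundle, and $H^j(F_m,\calO)=0$ for $0<j<m-2$.

\begin{prop}\label{twist}
Let $(W,\Delta)$ be a projective klt pair, and assume that
$K_W+\Delta\sim_\Q D$ for a Cartier divisor $D$. Then there
exists a contraction $f\colon X\to W$ with the following
properties:
\begin{itemize}
\item[(1)] $X$ is $\Q$-factorial and terminal, and
$K_X\sim f^*D$.
\item[(2)] $A_f=A_{W,\Delta}$.
\item[(3)] Over a dense open subset of $W$, the morphism $f$ is
smooth with fiber $F_m$, for some $m\ge 4$.
\item[(4)] Every prime divisor $P\subset W$ is dominated by a
prime divisor of $X$ which has multiplicity one in the pullback
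of $P$.
\end{itemize}
\end{prop}

\begin{proof}
We may replace $W$ by a small
$\Q$-factorialization~\cite[Corollary 1.4.3]{BCHM}. Fix a
rational top form $\omega$ on $W$, and let $K_W=(\omega)$. Choose
$m\ge 4$ and $\varphi\in\C(W)^\times$ such that $m\Delta$ is
Cartier and
\begin{equation}\label{phi}
K_W+\Delta=D+\frac{1}{m}(\varphi).
\end{equation}
Let $\mathcal K$ be the function field of the geometrically
integral hypersurface
$$
u_1^m+\dots+u_{m-1}^m=\varphi
$$
over $\C(W)$. It carries the top differential form
$$
\Omega=\omega\wedge
\frac{du_2\wedge\dots\wedge du_{m-1}}{u_1^{m-1}}.
$$

{\em Step 1}: There exists an equidimensional contraction
$f_0\colon X_0\to W$ with $\C(X_0)=\mathcal K$.

Let $U\subset W$ be an open subset on which $m\Delta$ has an
equation $s$. Set
$$
T_U=\{sy_0=y_1+\dots+y_{m-1}\}\subset U\times\PP^{m-1}.
$$
On overlaps we rescale $y_0$, so that $sy_0$ is unchanged. The
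$T_U$ then glue to a projective bundle $T\to W$ with fiber
$\PP^{m-2}$. The formulas $y_i/(sy_0)=u_i^m/\varphi$ make
$\mathcal K$ a finite extension of $\C(T)$. Let $X_0$ be the
normalization of $T$ in $\mathcal K$. It is projective and
equidimensional over $W$. The fibers are connected, because
$\C(W)$ is algebraically closed in $\mathcal K$.

{\em Step 2}: The divisor of $\Omega$ on $X_0$ is $f_0^*D$, and
$f_0$ satisfies (3) and (4).

Let $U$ be a smooth open subset of $W$ on which the integral
divisor $D-K_W$ is the divisor of a rational function $\ell$.
By~\eqref{phi}, $s=\varphi\ell^m$ is an equation of $m\Delta$ on
$U$. Consider the hypersurface
\begin{equation}\label{local}
X_U=\{sx_0^m=x_1^m+\dots+x_{m-1}^m\}\subset U\times\PP^{m-1}.
\end{equation}
We identify its function field with $\mathcal K$ by setting
$z_i:=x_i/x_0=\ell u_i$. Its singular points satisfy
$s=x_1=\dots=x_{m-1}=0$, so they form a subset of codimension at
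least $m-1$. Hence $X_U$ is normal. It is finite over $T_U$ by
$y_i=x_i^m$, and therefore $X_U=f_0^{-1}(U)$.

The fibers of $X_U\to U$ are isomorphic to $F_m$ where $s\ne0$,
and they are reduced cones where $s=0$. This gives (3) and (4).

The fibers have degree $m$ in $\PP^{m-1}$. By adjunction, the
residue form
$$
\rho=\frac{dz_2\wedge\dots\wedge dz_{m-1}}{z_1^{m-1}}
$$
generates the relative dualizing sheaf at every point of $X_U$.
Since $\Omega=\ell\,\omega\wedge\rho$, the divisor of $\Omega$ on
$X_U$ is the pullback of $(\ell)+K_W=D$. The sets $U$ cover the
smooth locus of $W$, and $f_0$ is equidimensional. So the sets
$X_U$ cover $X_0$ in codimension one, and $(\Omega)=f_0^*D$.

{\em Step 3}: $X_0$ is klt, and $A_{f_0}=A_{W,\Delta}$.

Let $\psi$ be an $m$-th root of $\varphi$, and let
$\pi\colon W'\to W$ be the normalization of $W$ in $\C(W)(\psi)$.
Set $K_{W'}=(\pi^*\omega)$, and define $\Delta'$ by
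$K_{W'}+\Delta'=\pi^*(K_W+\Delta)$. The sub-pair $(W',\Delta')$
is klt by (V2), and~\eqref{phi} becomes
$$
(\psi^{-1}\pi^*\omega)+\Delta'=\pi^*D.
$$
The functions $u_i/\psi$ satisfy the affine equation of $F_m$.
They identify $\mathcal K(\psi)$ with $\C(W'\times F_m)$, and
$$
\Omega=\psi^{-1}\pi^*\omega\wedge\omega_{F},
$$
where $\omega_F$ is a nowhere vanishing top form on $F_m$.
Therefore $(\Omega)+\Delta'\times F_m$ is the pullback of $D$ to
$W'\times F_m$. By Step 2, the canonical divisor of $X_0$ and the
log canonical divisor of $(W'\times F_m,\Delta'\times F_m)$ have
the same pullback to any model of $\mathcal K(\psi)$ which
dominates both varieties. So (V2) gives
$$
A_{X_0}(v'|_{\mathcal K})=
A_{W'\times F_m,\,\Delta'\times F_m}(v')
$$
for every divisorial valuation $v'$ of $\mathcal K(\psi)$. Each
divisorial valuation of $\mathcal K$ extends to such a $v'$, and
the product is klt. Hence $X_0$ is klt.

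Suppose that $v'$ restricts to non-trivial valuations $w'$ of
$\C(W')$ and $w$ of $\C(W)$. Since $F_m$ is smooth,
$$
A_{W'\times F_m,\,\Delta'\times F_m}(v')\ge
A_{W',\Delta'}(w')=A_{W,\Delta}(w).
$$
If $w'=c\ord_{P'}$, equality holds for $v'=c\ord_{P'\times F_m}$.
Every divisorial $w$ has an extension $w'$, so
$A_{f_0}(w)=A_{W,\Delta}(w)$.

{\em Step 4}: The divisor $K_{X_0}$ is Cartier by Step 2. The log
discrepancies of prime divisors over $X_0$ are therefore
integers, and they are positive by Step 3. Thus $X_0$ has
canonical singularities. By~\cite[Corollary 1.4.3]{BCHM}, there
exists a crepant birational contraction $X\to X_0$ with $X$
terminal and $\Q$-factorial. It is an isomorphism over the smooth
locus of $X_0$, and it does not change log discrepancies. The
composition $f\colon X\to W$ satisfies (1)--(4).
\end{proof}

\begin{example}
Let $W$ be a Fano manifold, let $S\in|-mK_W|$ be smooth, and take
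$\Delta=\frac1m S$ and $D=0$. The hypersurfaces~\eqref{local} are
then smooth, and $X=X_0$ is an anticanonical divisor in a
projective bundle over $W$.
\end{example}

\begin{cor}\label{ring}
For $(W,\Delta)$ and $D$ as in Proposition~\ref{twist}, the graded
ring $\bigoplus_{k\ge0}H^0(W,kD)$ is the canonical ring of a
smooth projective variety.
\end{cor}

\begin{proof}
Take a resolution of $X$. Its pluricanonical forms are those of
$X$, and $H^0(X,kK_X)=H^0(W,kD)$.
\end{proof}

\section{The moduli part}

We now produce a prescribed moduli part by moving points on a
line.

\begin{lem}\label{line}
Let $Y,D,\bB,\bM$ satisfy condition (ii) of Theorem~\ref{main}.
Let $p\colon W=Y\times\PP^1\to Y$ be the projection. Then there
exists a klt pair $(W,\Delta)$ such that $K_W+\Delta\sim_\Q p^*D$
and the discriminant of $p\colon(W,\Delta)\to Y$ is $\bB$.
\end{lem}

\begin{proof}
Let $d=\dim Y$. Choose a resolution $Y_1\to Y$, an integer
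$k>d+1$ and a base point free divisor $H$ on $Y_1$ such that
$k\bM=\overline{H}$. Since
$\bK+\bB\sim_\Q\overline{D}-\bM$, we have
\begin{equation}\label{desc}
\bK+\bB=\overline{K_{Y_1}+\bB_{Y_1}}.
\end{equation}

Let $G$ be the zero divisor of a general section of
$\calO(H)\boxtimes\calO(2k)$ on $W_1=Y_1\times\PP^1$. Fix a point
$(y,z)\in W_1$. Vanishing to order $d+2$ at $z$ along the line
$\{y\}\times\PP^1$ imposes $d+2$ independent conditions on the
section. Since $\dim W_1=d+1$, this happens nowhere for a general
section. Thus $G$ contains no fiber of $W_1\to Y_1$, and it cuts
on each fiber a divisor whose multiplicities are at most $d+1<k$.

Set $\Delta_1=\bB_{Y_1}\times\PP^1+\frac1kG$. Then
$K_{W_1}+\Delta_1$ is $\Q$-linearly equivalent to the pullback of
$D$, and $(W_1,\Delta_1)$ is klt over the generic point of $Y_1$.

Let $P$ be a prime divisor on a smooth model $Y_2\to Y_1$, and
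let $G_2$ be the pullback of $G$ to $W_2=Y_2\times\PP^1$.
By~\eqref{desc}, the crepant pullback of $\Delta_1$ to $W_2$ is
$\bB_{Y_2}\times\PP^1+\frac1kG_2$. The bound on multiplicities
and inversion of adjunction~\cite[Theorem 5.50]{KM} show that
$$
\Bigl(W_2,\ P\times\PP^1+\frac1kG_2\Bigr)
$$
is log canonical over the generic point of $P$. The log canonical
threshold in Definition~\ref{disc} is therefore $1-\mult_P\bB$.
This number is positive for every $P$. By (V1), $(W_1,\Delta_1)$
is klt, and its discriminant is $\bB$.

Let $\Delta$ be the push forward of $\Delta_1$ to $W$. It is
effective, because $\bB_Y$ is. The divisor $K_{W_1}+\Delta_1$ is
$\Q$-linearly equivalent to a pullback from $W$, so it is the
pullback of $K_W+\Delta$. Hence $(W,\Delta)$ and $(W_1,\Delta_1)$
have the same log discrepancies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Assume (i). The multiplicities of $\bB$ are less than one, since
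$X$ is klt. Let $P\subset Y$ be a prime divisor, and let
$E\subset X$ be a prime divisor which dominates $P$, of
multiplicity $e$ in the pullback of $P$. Then
$A_f(\ord_P)\le 1/e$, so $\bB_Y$ is effective. Finally, $\bM$ is
b-semi-ample by Theorem~\ref{bsa}.

Assume (ii). Let $p\colon(W,\Delta)\to Y$ be given by
Lemma~\ref{line}, and let $g\colon X\to W$ be given by
Proposition~\ref{twist} for the Cartier divisor $p^*D$. Set
$f=p\circ g$. Then $X$ is terminal and $K_X\sim f^*D$. For a
divisorial valuation $w$ of $\C(Y)$, (V1) gives
$$
A_f(w)=\min_{v}A_g(v)=\min_{v}A_{W,\Delta}(v)=A_p(w),
$$
where $v$ runs over the divisorial valuations of $\C(W)$ which
extend $w$. So the discriminant of $f$ is $\bB$, and its moduli
part is $\overline{D}-\bK-\bB\sim_\Q\bM$.
\end{proof}

\begin{rem}\label{frac}
A further obstruction appears for fractional $D$. Let $X$ be
canonical, let $f\colon X\to\PP^1$ be a contraction with
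$K_X\sim_\Q f^*D$, and assume that the generic fiber has trivial
canonical bundle. We may choose $K_X$ vertical, and then $D$ such
that $K_X=f^*D$. If $\deg D$ is not an integer, $f$ has a multiple
fiber, and $\deg\bB_{\PP^1}\ge\frac12$. Hence $\deg D$ does not
lie in the interval $(-2,-\frac32)$, although every rational
number in this interval is the degree of a klt log canonical
divisor on $\PP^1$.
\end{rem}

\section{Irreducible Calabi--Yau varieties}

\begin{defn}\cite{GKP}\label{icy}
A projective variety $X$ of dimension $n\ge2$, with canonical
singularities and $K_X\sim0$, is an {\em irreducible Calabi--Yau
variety} if $H^i(\tilde X,\calO_{\tilde X})=0$ for $0<i<n$ and
for every quasi-\'etale cover $\tilde X\to X$.
\end{defn}

By Hodge symmetry~\cite[Proposition 6.9]{GKP}, the vanishing means
that the smooth locus of $\tilde X$ has no non-zero regular
$i$-form.

\begin{lem}\label{cover}
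Let $(W,\Delta)$ be a Calabi--Yau pair such that all
quasi-\'etale covers of $W$ are rationally connected. Let
$f\colon X\to W$ be given by Proposition~\ref{twist} for $D=0$.
Then $X$ is an irreducible Calabi--Yau variety.
\end{lem}

\begin{proof}
Let $\tilde X\to X$ be a quasi-\'etale cover of degree $e$. Then
$\tilde X$ has canonical singularities and $K_{\tilde X}\sim0$.
The cover is \'etale over the smooth locus of $X$, by purity.
This locus contains the general fiber $F_m$ of $f$, which is
simply connected. So the preimage of a general fiber consists of
$e$ copies of $F_m$. In the Stein factorization
$$
\tilde X\stackrel{h}{\longrightarrow}\tilde W\longrightarrow W,
$$
the general fiber of $h$ is therefore $F_m$, the second map has
degree $e$, and $\tilde X$ is the normalization of the main
component of $X\times_W\tilde W$.

Let $P\subset W$ be a prime divisor, and let $E\subset X$ be a
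divisor as in Proposition~\ref{twist}.(4). The morphism $f$ is
smooth at the generic point of $E$. Over this point,
$X\times_W\tilde W$ is smooth over $\tilde W$, so it coincides
with $\tilde X$. If $\tilde W\to W$ were ramified over $P$, then
$\tilde X\to X$ would be ramified over $E$. Thus $\tilde W\to W$
is quasi-\'etale. Consequently $\tilde W$ is rationally connected.
It underlies a klt pair, so it has rational singularities. We
obtain
$$
H^i(\tilde W,\calO_{\tilde W})=0\ \ (i\ne0),\qquad
H^i(\tilde W,\omega_{\tilde W})=0\ \ (i\ne\dim W).
$$

Let $r=m-2$. By Koll\'ar~\cite{Ko}, the sheaves
$R^jh_*\omega_{\tilde X}$ are torsion free, and
$R^rh_*\omega_{\tilde X}\simeq\omega_{\tilde W}$. These results
apply since both varieties have rational singularities. We have
$\omega_{\tilde X}\simeq\calO_{\tilde X}$, and
$H^j(F_m,\calO)=0$ for $j\ne0,r$. So the only non-zero direct
images of $\calO_{\tilde X}$ are $\calO_{\tilde W}$ in degree $0$
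and $\omega_{\tilde W}$ in degree $r$. The Leray spectral sequence
gives $H^i(\tilde X,\calO_{\tilde X})=0$ for $0<i<r+\dim W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{irr}]
If (ii) holds, Lemma~\ref{cover} applied to $(Y',\Delta')$ gives
(i), with $X$ terminal. A variety of Fano type underlies a
Calabi--Yau pair. Its quasi-\'etale covers are again of Fano type,
hence rationally connected~\cite{Zh06}. So it satisfies (ii) with
$Y'=Y$.

Conversely, let $f\colon X\to Y$ be as in (i), with discriminant
$\bB$ and moduli part $\bM$.

{\em Step 1}: There exist a Calabi--Yau pair $(Y',\Delta')$ and a
birational contraction $Y'\to Y$ such that the center on $Y'$ of
every prime divisor of $X$ has codimension at most one.

By Theorem~\ref{bsa}, there exist a resolution $Y_1\to Y$, an
integer $k\ge2$ and a base point free divisor $H$ on $Y_1$ with
$k\bM\sim\overline{H}$. We may assume that $\bB_{Y_1}$ has simple
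normal crossings support, and that $H$ is a general member of its
linear system. Let $\Delta$ be the push forward of
$\bB_{Y_1}+\frac1kH$ to $Y$. Then $(Y,\Delta)$ is a Calabi--Yau
pair, and $A_{Y,\Delta}\le A_f$.

Only finitely many prime divisors $E_i\subset X$ have an image of
codimension at least two in $Y$. By (V1), $\ord_{E_i}$ restricts
to $e_i\ord_{P_i}$, where $P_i$ is an exceptional divisor over $Y$
and $e_i$ is a positive integer. We have
$$
A_{Y,\Delta}(\ord_{P_i})\le A_f(\ord_{P_i})\le\frac{1}{e_i}\le1 .
$$
By~\cite[Corollary 1.4.3]{BCHM}, there exists a birational
contraction $Y'\to Y$ whose exceptional divisors are exactly the
$P_i$. The crepant pullback $\Delta'$ of $\Delta$ is effective,
and $(Y',\Delta')$ has the required property.

{\em Step 2}: Every quasi-\'etale cover $\tilde Y\to Y'$ is
rationally connected.

Let $\tilde X$ be the normalization of $X$ in the field
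$\C(X)\otimes_{\C(Y)}\C(\tilde Y)$. By Step 1, $\tilde X\to X$ is
quasi-\'etale. Suppose that $\tilde Y$ is not rationally
connected. By~\cite{GHS}, it dominates a smooth projective variety
$Z$ which is not uniruled, of dimension $p$ with
$0<p<\dim X$. A theorem of Zhang~\cite{Zh05} states that a
non-uniruled manifold, dominated by a log canonical pair with
$-(K+\Delta)$ nef, has Kodaira dimension zero. Since $\tilde X$
dominates $Z$, we have $\kappa(Z)=0$.

Write a non-zero pluricanonical form of $Z$ as
$a\,\zeta^{\otimes l}$, where $a$ is a rational function and
$\zeta$ is a rational $p$-form. Its pullback $\eta$ is a non-zero
section of $(\Omega^p)^{\otimes l}$ on the smooth locus of
$\tilde X$. Let $C\subset\tilde X$ be a general complete
intersection curve of large degree. Since $\tilde X$ is not
uniruled, $\Omega^1|_C$ is nef~\cite{Mi}. It has degree zero, so
$(\Omega^p)^{\otimes l}|_C$ is semistable of degree zero.
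Therefore $\eta$ has no zeros on $C$, and hence none in
codimension one.

It follows that $a$ has order divisible by $l$ along every prime
divisor of $\tilde X$. Adjoining a root $a^{1/l}$ gives a
quasi-\'etale cover of $X$, on whose smooth locus $a^{1/l}\zeta$
is a non-zero regular $p$-form. This contradicts the assumption
on $X$.
\end{proof}

\section{Nef cones of Calabi--Yau pairs}

For a projective variety $Y$, let $\Nef^+(Y)$ be the convex cone
spanned by the rational nef classes. We use Looijenga's criterion
in the following form.

\begin{thm}\cite[Proposition 4.1, Application 4.14]{Lo}\label{loo}
Let $\Gamma$ be a group of automorphisms of $Y$, and let
$\Sigma\subset\Nef^+(Y)$ be a rational polyhedral cone whose
$\Gamma$-translates cover the ample cone. Then
$\Gamma\cdot\Sigma=\Nef^+(Y)$, and the action of $\Gamma$ on
$\Nef^+(Y)$ has a rational polyhedral fundamental domain.
\end{thm}

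\begin{proof}[Proof of Theorem~\ref{cone}]
Let $(Y,\Delta)$ be a $\Q$-factorial Calabi--Yau pair, and let
$f\colon X\to Y$ be given by Proposition~\ref{twist} for $D=0$.
The trace on $Y$ of the discriminant of $f$ is $\Delta$. By
assumption, there exists a rational polyhedral cone
$\Pi\subset\Nef^e(X)$ whose translates under $\Aut(X)$ cover
$\Nef^e(X)$.

Call a face of $\Pi$ {\em relevant} if its relative interior
contains a class $(f\gamma)^*h$, with $\gamma\in\Aut(X)$ and
$h\in N^1(Y)_\R$ ample. Let $\Pi_1,\dots,\Pi_t$ be the relevant
faces, and fix such a couple $(\gamma_i,h_i)$ for each of them.
Set
$$
\Sigma_i=\{h\in N^1(Y)_\R;\ (f\gamma_i)^*h\in\Pi\},\qquad
\Sigma=\Sigma_1+\dots+\Sigma_t.
$$
These are rational polyhedral cones of nef classes.

{\em Step 1}: The $\Aut(Y,\Delta)$-translates of $\Sigma$ cover
the ample cone.

Let $h$ be ample. For some $\gamma\in\Aut(X)$ and some $i$, the
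class $(f\gamma)^*h$ lies in the relative interior of $\Pi_i$.
Two classes in this relative interior vanish on the same curves.
So the contractions $f\gamma$ and $f\gamma_i$ contract the same
curves, and $f\gamma=gf\gamma_i$ for some $g\in\Aut(Y)$. Both
$f\gamma$ and $f\gamma_i$ have discriminant $\Delta$ on $Y$.
Therefore $g\in\Aut(Y,\Delta)$, and $g^*h\in\Sigma_i$.

{\em Step 2}: $\Sigma\subset\Nef^e(Y)$.

Let $h\in\Sigma_i$. Then $f^*h$ is the class of an effective
$\R$-divisor $G$. Let $r=\dim X-\dim Y$, and let $V\subset X$ be
the intersection of $r$ general very ample divisors. The map
$V\to Y$ is generically finite, of some degree $c>0$. The divisor
$G_Y=f_*(G|_V)$ is effective, and it is $\R$-Cartier since $Y$ is
$\Q$-factorial. By the projection formula, $G_Y-ch$ has zero
intersection with every product of $\dim Y-1$ Cartier divisors.
By the Hodge index theorem, $G_Y\equiv ch$.

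{\em Step 3}: By Theorem~\ref{loo} and the previous steps,
$\Aut(Y,\Delta)$ has a rational polyhedral fundamental domain on
$\Nef^+(Y)$, and $\Nef^+(Y)\subset\Nef^e(Y)$. It remains to check
the opposite inclusion, which is well known. Let $N$ be an
effective nef $\R$-divisor. For small $\epsilon>0$, the pair
$(Y,\Delta+\epsilon N)$ is klt, and its log canonical divisor is
numerically equivalent to $\epsilon N$. The log canonical
boundaries $\Theta$ supported on $\Delta+N$, with $K_Y+\Theta$
nef, form a rational polytope (Shokurov,
see~\cite[Proposition 3.2]{Bi}). So the class of $\epsilon N$ is a
convex combination of rational nef classes.
\end{proof}

\end{document}
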